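\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,enumitem,mathtools}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\emph{(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{3}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
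\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title[Arbitrary multi-solitons for the 4D cubic wave equation]{Construction of global and blow-up multi-solitons with arbitrary profiles and speeds for the focusing 4D cubic wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the energy-critical equation
\begin{equation*}
\partial_{tt}u-\Delta u-u^{3}=0,\quad x\in\R^{4}.
\end{equation*}
By a theorem of Duyckaerts-Jia-Kenig-Merle, a solution which is bounded in the energy space splits, along a sequence of times, into radiation and finitely many traveling waves. We prove the converse: every finite list of traveling waves occurs, both in a global solution and at a single point of type II blow-up. The profiles are arbitrary stationary states, possibly degenerate. The speeds are arbitrary, possibly equal. The decomposition holds in continuous time, the common scale follows any prescribed power law below the self-similar one, and the radiation can be prescribed up to an arbitrarily small error.

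The obstacle is that the kernel of the linearized operator is unknown. We hold it in place by the pressure of incoming waves, balanced against a slowly varying background field.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main result}
This article is about the equation
\begin{equation}\label{wave}
\Box u=u^{3},\qquad \Box=\partial_{tt}-\Delta,\quad x\in\R^{4}.
\end{equation}
A solution on an interval is a real function $u\in L^{3}_{\rm loc}L^{6}$ such that $\vec u=(u,\partial_{t}u)$ is continuous with values in $\cH=\dot H^{1}\times L^{2}$; see \cite{KM} for the Cauchy theory. A \emph{free wave} is a solution of $\Box v=0$ with data in $\cH$.

Let $\Sigma$ be the set of nonzero $Q\in\dot H^{1}(\R^{4})$ such that $-\Delta Q=Q^{3}$. It contains the ground state $W=(1+|x|^{2}/8)^{-1}$ and many sign-changing states \cite{Ding,PMPP}, which have not been classified. The kernel
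\begin{equation*}
\cZ_{Q}=\{\phi\in\dot H^{1}:\Delta\phi+3Q^{2}\phi=0\}
\end{equation*}
has been computed only in special cases, such as \cite{MW}.

For $|\ell|<1$, let $\gamma=(1-|\ell|^{2})^{-1/2}$, and let $\sL_{\ell}$ be the linear map which multiplies $\ell$ by $\gamma$ and fixes $\ell^{\perp}$. With $Q_{\ell}=Q\circ\sL_{\ell}$, the function $Q_{\ell}(x-\ell t)$ is a traveling wave of \eqref{wave}. We write
\begin{equation*}
\vec Q[\ell,\lambda,x_{0}]=\Big(\frac1\lambda Q_{\ell},\,-\frac1{\lambda^{2}}\,\ell\cdot\nabla Q_{\ell}\Big)\Big(\frac{\cdot-x_{0}}{\lambda}\Big).
\end{equation*}

Let $u$ be a solution which stays bounded in $\cH$ up to its maximal time $T_{+}$. Either $T_{+}=+\infty$ or, after a translation, $T_{+}=0$ and the origin is a singular point. Duyckaerts-Jia-Kenig-Merle \cite{DJKM} proved that, along a sequence of times tending to $T_{+}$,
\begin{equation}\label{resolution}
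\vec u(t)=\vec v(t)+\sum_{n=1}^{N}\vec Q_{n}[\ell_{n},\lambda_{n}(t),x_{n}(t)]+o_{\cH}(1)
\end{equation}
(near the origin if $T_{+}=0$). Here $v$ is a free wave, $Q_{n}\in\Sigma$, $\lambda_{n}/t\to0$, $x_{n}/t\to\ell_{n}$, and the traveling waves decouple. This leaves open which lists $(Q_{n},\ell_{n})_{n}$ can appear. We show that all of them do.

\begin{theorem}[Every list of traveling waves occurs]\label{main}
Let $N\ge1$. For $n=1,\dots,N$, let $Q_{n}\in\Sigma$ and $\ell_{n}\in\R^{4}$ with $|\ell_{n}|<1$, repetitions being allowed. Let $\nu\in\R\setminus\{1\}$, and set
\begin{equation*}
T_{+}=+\infty\ \ \text{if}\ \nu<1,\qquad T_{+}=0\ \ \text{if}\ \nu>1.
\end{equation*}
There exist $\mu_{n}>0$, points $y_{n}\in\R^{4}$ such that the pairs $(\ell_{n},y_{n})$ are distinct, and $\kappa$ strictly between $\nu$ and $1$, with the following property.

For every free wave $v^{\star}$ and every $\varepsilon>0$, there exist a solution $u$ of \eqref{wave} on an interval $[T_{1},T_{+})$ and a free wave $v$ such that $\|\vec v(0)-\vec v^{\,\star}(0)\|_{\cH}<\varepsilon$ and
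\begin{equation}\label{limit}
\lim_{t\uparrow T_{+}}\Big\|\vec u(t)-\vec v(t)-\sum_{n=1}^{N}\vec Q_{n}\big[\ell_{n},\ \mu_{n}|t|^{\nu},\ \ell_{n}t+y_{n}|t|^{\kappa}\big]\Big\|_{\cH}=0.
\end{equation}
If the speeds $\ell_{n}$ are distinct, one can take $\mu_{n}=1$ and $y_{n}=0$ for all $n$.
\end{theorem}

\begin{remark}
For $\nu=0$ and distinct speeds, $u$ behaves at $+\infty$ like $\sum_{n}(Q_{n})_{\ell_{n}}(x-\ell_{n}t)$ plus a free wave, which can be taken as small as one wishes. There is no condition of nondegeneracy, decay, sign or collinearity. For $\nu>1$, $u$ is a type II blow-up solution in which $N$ arbitrary traveling waves collapse at the origin. Every exponent $\nu>1$ is reached.
\end{remark}

\begin{remark}
We do not claim that $v$ can be taken equal to $0$. For ground states with fixed scales, this is conjectured to be impossible in \cite[Remark 1.4]{Y4}, and Theorem~\ref{main} does not address that question. When several speeds coincide, the constants $\mu_{n}$ and $y_{n}$ are chosen by the proof (Lemma~\ref{le:config}). We claim no regularity beyond the energy space.
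\end{remark}

\begin{remark}
The mechanism is as follows. Near a soliton, write $u=Q+b$, where $b$ is a small solution of the linearized equation which oscillates in time. The time average of $3Qb^{2}$ exerts a force on $\cZ_{Q}$. These forces form a convex cone, and we do not know whether it fills the dual of $\cZ_{Q}$. However, if $Q\sim q|x|^{-2}$ with $q\neq0$, they can exactly balance a constant external field with the sign of $-q$. Around this equilibrium, every smaller force can be compensated by modulating the amplitudes of the waves (Proposition~\ref{pr:frozen}). We create such a field at each soliton, using a free wave and the tails of its neighbors. States with $q=0$ are reached as slow limits of their conformal images.
\end{remark}

Multi-solitons of the energy-critical wave equation were first built by Martel-Merle \cite{MM1} in dimension 5, from ground states; see \cite{MM2} for arbitrary distinct speeds and \cite{Y5} for nondegenerate excited states. Our starting point is the work of Yuan \cite{Y4} in dimension 4. It produces multi-solitons without radiation, with distinct collinear speeds, from a nondegenerate excited state chosen to decay faster than $W$, and it identifies the slow decay of $W$ and of the kernel as the obstruction to going further. Multi-bubbles made of ground states were constructed in \cite{JM} in dimension 5 and in \cite{GJZ} in dimension 4. Type II blow-up with one ground state goes back to \cite{KST,KS} in dimension 3 and to \cite{HR} in dimension 4, where the rates $|t|^{\nu}$ with $\nu>2$ are treated in \cite{Sam}. In dimension 3, Kadar constructed global \cite{Kad1} and blow-up \cite{Kad2} solutions containing several ground states with distinct speeds. In \cite{Kad1}, radiation is used to cancel their interactions.

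The work closest to ours in method is that of Chen-Holmer-Shen. The idea of steering the kernel modes by the quadratic effect of incoming radiation, and of reading this effect on integrals along lines, comes from their paper \cite{CHS1}. It is applied there to a single, specific nondegenerate state in dimension 5, to show that the profile in \eqref{resolution} need not converge. In dimension 3, see \cite{CHS2} for bubble towers based on a particular sign-changing state, and \cite{CHS3} for one soliton moving along an arc of stationary states, as well as for the resolution along prescribed sequences of times. As far as we know, no earlier construction, in any dimension, covers all the lists in \eqref{resolution}. We also borrow two general ideas. Linearizing a control problem around a nontrivial reference solution is Coron's return method \cite{Coron}. Operator-valued Wiener inversion \cite{BP} was used for wave equations with a potential by Beceanu-Goldberg \cite{BG}.

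Section~\ref{S2} solves the control problem for one traveling wave with frozen parameters. Section~\ref{S3} builds a family of approximate solutions close to the sum of $N$ solitons. In Section~\ref{S4}, a fixed point argument selects an exact solution in this family.

\subsection{Notation}
We set $\jp y=(1+|y|^{2})^{1/2}$. The spaces $L^{2}_{m}$ and $H^{i}_{m}$ are $L^{2}(\R^{4})$ and $H^{i}(\R^{4})$ with the weight $\jp y^{m}$ on all derivatives. We use in particular
\begin{equation*}
X=L^{2}_{-12/5},\qquad Y=L^{2}_{3/2}.
\end{equation*}
Bounded functions belong to $X$. For a Banach space $E$, we write $L^{\infty}E=L^{\infty}(\R;E)$, with variable $s$. The \emph{spectrum} of an element of $L^{\infty}E$ is the support of its Fourier transform in $s$. We fix $\bar\ell$ with $\max_{n}|\ell_{n}|<\bar\ell<1$, and we set
\begin{equation*}
\Delta_{\ell}=\Delta-(\ell\cdot\nabla)^{2},\qquad \sS(\sigma)=\frac{\sin(\sigma\sqrt{-\Delta})}{\sqrt{-\Delta}}.
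\end{equation*}
The kernel of $\sS(\sigma)$ vanishes for $|x|>|\sigma|$, and is a constant multiple of $\pm(\sigma^{2}-|x|^{2})^{-3/2}$ for $|x|<|\sigma|$. We use freely the Sobolev and Hardy inequalities, and the Strichartz estimate which bounds $u$ in $L^{3}L^{6}$ and $\vec u$ in $L^{\infty}\cH$ by the data in $\cH$ and $\Box u$ in $L^{1}L^{2}$.

\section{Preliminaries}\label{S2}
\subsection{Transforms and behavior at infinity}\label{SS:trans}
The Kelvin transform $\K f(x)=|x|^{-2}f(x/|x|^{2})$ is an isometry of $\dot H^{1}$. It preserves $\Sigma$ and maps $\cZ_{Q}$ onto $\cZ_{\K Q}$; see \cite{DKM}. The space $\cZ_{Q}$ has finite dimension, and $Q$ and the elements of $\cZ_{Q}$ are real analytic.

Let $\phi\neq0$ be either $Q$ or an element of $\cZ_{Q}$. By the equation of $\K\phi$, the first nonzero term of its Taylor series at $0$ is a homogeneous harmonic polynomial $H$, of some degree $l\ge0$. Hence
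\begin{equation}\label{tail}
\phi(x)=H(x)|x|^{-2l-2}+O(|x|^{-l-3})\quad\text{as }|x|\to\infty.
\end{equation}
We call $q=\K Q(0)=\lim_{|x|\to\infty}|x|^{2}Q(x)$ the \emph{charge} of $Q$.

\begin{lemma}\label{le:line}
Let $Q\in\Sigma$ have charge $q\ne0$. Let $\phi\in\cZ_{Q}\setminus\{0\}$ satisfy $q\int Q^{2}\phi\le0$. Then the integral of $Q\phi$ along some line is negative.
\end{lemma}
\begin{proof}
We have $3\int Q^{2}\phi=-\int\Delta\phi=4\pi^{2}\K\phi(0)$. Thus, in \eqref{tail}, either $l=0$ and $qH<0$, or $l\ge1$ and $H$ has mean zero on $\Sp$. In both cases $qH(\omega)<0$ for some $\omega\in\Sp$. Since $H$ is harmonic,
\begin{equation*}
H(\nabla)|x|^{-4}=(-2)^{l}(l+1)!\,H(x)|x|^{-2l-4}.
\end{equation*}
Moreover, the integral of $|x|^{-4}$ over $\{x\cdot\omega=R\}$ is $\pi^{2}/R$. Therefore, for $R$ large,
\begin{equation*}
\int_{x\cdot\omega=R}Q\phi=\frac{\pi^{2}qH(\omega)}{2^{l}(l+1)}R^{-l-1}+O(R^{-l-2})<0,
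\end{equation*}
and we conclude by Fubini's theorem.
\end{proof}

For the rest of this section we fix $Q\in\Sigma$, with charge $q$. We attach to it a sign $\varsigma$ and a vector $\mathbf e$ with $|\mathbf e|\le1$. If $q\ne0$, then $\varsigma=\operatorname{sgn}q$ and $\mathbf e=0$. If $q=0$, then $\varsigma=1$, and $\mathbf e$ is such that $\K Q(a\mathbf e)>0$ for $0<a\le1$. This is possible because a nonconstant homogeneous harmonic polynomial takes positive values. For $a\in[0,1]$, set
\begin{equation*}
Q^{a}(x)=\frac1{|x|^{2}}\K Q\Big(\frac{x}{|x|^{2}}+a\mathbf e\Big)=\frac1{J}\,Q\Big(\frac{x+a|x|^{2}\mathbf e}{J}\Big),\quad J=1+2a\,\mathbf e\cdot x+a^{2}|\mathbf e|^{2}|x|^{2}.
\end{equation*}
Then $Q^{a}\in\Sigma$ and $Q^{0}=Q$. For $a>0$, the charge of $Q^{a}$ is nonzero and has sign $\varsigma$. The same transform maps $\cZ_{Q}$ onto $\cZ_{Q^{a}}$.

For $p=(a,\ell)$ in $\cP=(0,1]\times\{|\ell|\le\bar\ell\}$, we set
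\begin{equation*}
P=Q^{a}\circ\sL_{\ell},\qquad V=3P^{2},\qquad \cZ_{p}=\{\phi\in\dot H^{1}:\Delta_{\ell}\phi+V\phi=0\}.
\end{equation*}
Then $-\Delta_{\ell}P=P^{3}$. Transporting a basis of $\cZ_{Q}$ gives a basis $(\phi_{k})$ of $\cZ_{p}$. By the two formulas for $Q^{a}$, used for $|x|\ge\frac12$ and for $|x|\le\frac12$ respectively, we have, uniformly on $\cP$,
\begin{equation}\label{symbol}
|\partial_{p}^{i}\nabla^{i'}P|+|\partial_{p}^{i}\nabla^{i'}\phi_{k}|\lesssim\jp y^{-2-i'}\quad\text{for all }i,i'\ge0.
\end{equation}

\subsection{Free waves}
\begin{lemma}[Local decay]\label{le:local}
Let $\varphi(\sigma)=\sS(\sigma)g$. For all $\sigma\in\R$, $\xi\in\R^{4}$ and $1\le m<3$,
\begin{align}
\|(\varphi,\nabla_{\sigma,x}\varphi)(\sigma,\xi+\cdot)\|_{L^{2}_{-m}}&\lesssim\jp{|\sigma|-|\xi|}^{-m}\|g\|_{L^{2}_{m}},\label{ld1}\\
\|\varphi(\sigma)\|_{X}&\lesssim\big\|\jp{|\sigma|-|x|}^{-3/4}g\big\|_{L^{2}},\label{ld2}\\
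\|\varphi(\sigma,\xi+\cdot)\|_{X}&\lesssim|\sigma|^{-3/5}\|g\|_{Y}.\label{ld3}
\end{align}
\end{lemma}
\begin{proof}
Proof of \eqref{ld1}. By conservation of energy and the Hardy inequality, the left-hand side is $O(\|g\|_{L^{2}})$. Let $R=\big||\sigma|-|\xi|\big|\ge1$. The previous bound handles the part of $g$ in $\{|x|\ge R/4\}$, so we assume that $g$ is supported in $\{|x|\le R/4\}$. Let $y$ be the variable in the norm. Since $\|g\|_{\dot H^{-1}}\lesssim\|g\|_{L^{2}_{1}}$, we have $\|(\varphi,\nabla_{\sigma,x}\varphi)(\sigma)\|_{L^{2}}\lesssim\|g\|_{L^{2}_{1}}$, which handles the region $|y|\ge R/4$. For $|x|,|y|\le R/4$, the kernel of $\sS(\sigma)$ and its first derivatives at $\xi+y-x$ are $O(R^{-3})$. It remains to observe that $R^{-3}\int_{|y|\le R}\jp y^{-2m}\lesssim R^{-m}$.

Proof of \eqref{ld2}. Write $g=\sum g_{R}$, with $R\geq1$ dyadic and $R\le\jp{|\sigma|-|x|}<2R$ on the support of $g_{R}$. It suffices to prove $\|\sS(\sigma)g_{R}\|_{X}\lesssim R^{-1}\|g_{R}\|_{L^{2}}$. For $R\le4$, and in the region $|y|\ge R/4$, this follows from the energy and Hardy inequalities. Otherwise only $\{|x|<|\sigma|\}$ contributes. There the kernel is $O((|\sigma|R)^{-3/2})$, and the support of $g_{R}$ has measure $O(|\sigma|^{3}R)$. This gives the bound pointwise.

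Finally, \eqref{ld3} follows from the inclusions $Y\subset L^{10/7}$, $L^{10/3}\subset X$ and the estimate $\|\sS(\sigma)\|_{L^{10/7}\to L^{10/3}}\lesssim|\sigma|^{-3/5}$ of \cite{Str}.
\end{proof}

\begin{lemma}[Superposition along a curve]\label{le:curve}
Let $\Gamma=\{(t',x(t'))\}$ be a curve with $|x'|\le\bar\ell$, and let $\Lambda>0$. For each $t'$, let $\lambda'\approx\Lambda$, and let $\varphi_{t'}$ be a free wave whose data have norm at most $1$ in $H^{10}_{17/6}\times H^{10}_{17/6}$. Then
\begin{equation*}
\int\Big|\varphi_{t'}\Big(\frac{t-t'}{\lambda'},\frac{x-x(t')}{\lambda'}\Big)\Big|\frac{\mathrm{d}t'}{\Lambda}\lesssim\Big\langle\frac{\operatorname{dist}((t,x),\Gamma)}{\Lambda}\Big\rangle^{-4/3}.
\end{equation*}
\end{lemma}
\begin{proof}
A free wave whose data are bounded in $H^{10}\times H^{10}$ and supported in a fixed ball is $O(\jp\sigma^{-3/2}\jp{|\sigma|-|\xi|}^{-3/2})$ at $(\sigma,\xi)$. This is the classical dispersive bound, combined with the explicit kernel inside the cone. Cut the data of $\varphi_{t'}$ into such pieces, centered at $k\in\mathbb Z^{4}$, and use the Cauchy-Schwarz inequality. We have
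\begin{equation*}
\sum_{k}\jp{|\sigma|-|\xi-k|}^{-3}\jp k^{-17/3}\lesssim\jp{|\sigma|-|\xi|}^{-8/3}.
\end{equation*}
Indeed, the terms with $|k|\le\frac12\big||\sigma|-|\xi|\big|$ contribute $O(\jp{|\sigma|-|\xi|}^{-3})$, and those with $\jp k\approx R$ contribute $O(R^{3-17/3})$. Thus $|\varphi_{t'}(\sigma,\xi)|\lesssim\jp\sigma^{-3/2}\jp{|\sigma|-|\xi|}^{-4/3}$.

Now let $\sigma=(t-t')/\Lambda$, $\xi=(x-x(t'))/\Lambda$, and let $\delta$ be the distance to $\Gamma$ divided by $\Lambda$. One of the two brackets is $\gtrsim\jp\delta$, so the integrand is
\begin{equation*}
\lesssim\jp\delta^{-4/3}\big(\jp\sigma^{-3/2}+\jp{|\sigma|-|\xi|}^{-4/3}\big).
\end{equation*}
On each side of $t'=t$, the function $|\sigma|-|\xi|$ of $t'/\Lambda$ is bi-Lipschitz, since $\bar\ell<1$. The lemma follows.
\end{proof}

For a function $c$ on $\R\times\Sp$, consider the superposition of plane waves
\begin{equation*}
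\cR c(t,x)=\int_{\Sp}c(t-\omega\cdot x,\omega)\dd\omega.
\end{equation*}
Its Fourier transform in $x$ is a constant multiple of
\begin{equation}\label{fourier}
|\xi|^{-3}\Big(e^{\ii t|\xi|}\,\hat c\big(|\xi|,-\xi/|\xi|\big)+e^{-\ii t|\xi|}\,\hat c\big(-|\xi|,\xi/|\xi|\big)\Big).
\end{equation}
Hence $\cR$ is a multiple of an isometry from $\dot H^{-1/2}(\R;L^{2}(\Sp))$ onto the space of free waves. The smooth compactly supported $c$ with mean zero in the first variable are dense in the former space. If $c$ is supported in $[-R,R]\times\Sp$, then $\cR c$ vanishes for $|t|>|x|+R$.

Our controls belong to the Banach space $\cV$ of complex free waves $\varphi(\sigma,\xi)$ which vanish for $|\sigma|>|\xi|+1$, with the norm of the data in $H^{10}_{3}\times H^{10}_{3}$. Such a wave is bounded in $H^{1}\times L^{2}$. By the support property, for all $m\geq0$,
\begin{equation}\label{ld4}
\|(\varphi,\nabla_{\sigma,x}\varphi)(\sigma,\xi+\cdot)\|_{L^{2}_{-m}}\lesssim\jp\sigma^{-m}\|\varphi\|_{\cV}\quad\text{if }|\xi|\le\bar\ell|\sigma|.
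\end{equation}
Fix $\zeta\in C_{c}^{\infty}(-1,1)$ such that $\hat\zeta$ vanishes to order $10$ at the origin and nowhere else on $\R$. For instance, take the tenth derivative of $e^{-\sigma^{2}}(\zeta_{1}*\zeta_{1})$, with $\zeta_{1}\ne0$ real, even and of small support. By \eqref{fourier}, $\cR(\zeta\otimes f)\in\cV$ for every $f\in C^{\infty}(\Sp)$.

\subsection{Spectral theory}
We work in the variables $s=t$, $y=x-\ell t$. For $g\in L^{\infty}L^{2}_{m}$ and $\psi\in L^{\infty}\cV$, set
\begin{align*}
\sG_{\ell}g(s,y)&=\int_{-\infty}^{0}\big[\sS(-\sigma)g(s-\sigma)\big](y+\ell\sigma)\dd\sigma,\\
\sF_{\ell}\psi(s,y)&=\int_{\R}\big[\psi(s-\sigma)\big](\sigma,y+\ell\sigma)\dd\sigma.
\end{align*}
Thus $\sG_{\ell}g$ is the advanced solution of the wave equation with source $g$, and $\sF_{\ell}\psi$ solves the free equation. By \eqref{ld1} and \eqref{ld4}, for $1<m<3$, both operators are convolutions in $s$ whose kernels, as operators into $H^{1}_{-m}$, are $O(\jp\sigma^{-m})$. As operators into $L^{2}_{-m}$, the kernels are piecewise continuous in $\sigma$, and they change by $O(\min(1,|\sigma||\ell-\ell'|)\jp\sigma^{-m})$ when $\ell$ is replaced by $\ell'$. Consequently,
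\begin{equation}\label{holder}
\begin{gathered}
\text{the kernels depend on $\ell$, in $L^{1}_{\sigma}$, in a H\"older way,}\\
\text{with exponent $\tfrac13$ if $m=\tfrac32$, and $\tfrac45$ if $m=\tfrac{19}{10}$.}
\end{gathered}
\end{equation}
Define the symbols $\hat\sG(\tau)$, and $\hat\varphi(\tau)$ for $\varphi\in\cV$, by
\begin{equation*}
\sG_{\ell}(e^{\ii\tau s}g)=e^{\ii\tau s}\hat\sG(\tau)g,\qquad \sF_{\ell}(e^{\ii\tau s}\varphi)=e^{\ii\tau s}\hat\varphi(\tau),
\end{equation*}
and set $A(\tau)=1-V\hat\sG(\tau)$.

\begin{lemma}\label{le:A}
Let $1<m<2$. The operator $A(\tau)$ is invertible on $L^{2}_{m}$ for $\tau\in\R\setminus\{0\}$. The operator $A(0)$ is Fredholm of index $0$, with kernel $V\cZ_{p}$ and range $\{f:\int f\phi=0\text{ for all }\phi\in\cZ_{p}\}$.
\end{lemma}
\begin{proof}
Multiplication by $V$ is compact from $H^{1}_{-m}$ to $L^{2}_{m}$, so $A(\tau)$ is Fredholm of index $0$. The advanced fundamental solution is Lorentz invariant. Therefore the map $f\mapsto e^{-\ii\gamma^{2}\tau\ell\cdot y}f(\sL_{\ell}y)$ conjugates $\hat\sG(\tau)$ to $R_{0}=(-\Delta-(\gamma\tau+\ii0)^{2})^{-1}$. Let $\tau\ne0$ and $g=3(Q^{a})^{2}R_{0}g$ with $g\in L^{2}_{m}$. The potential is real and $O(\jp y^{-4})$. By Agmon's theorem \cite{Agmon}, $R_{0}g\in L^{2}$, and by Kato's theorem on the absence of positive eigenvalues \cite{Kato}, $R_{0}g=0$. For $\tau=0$, we have $\hat\sG(0)=(-\Delta_{\ell})^{-1}$. Since $L^{2}_{1}\subset\dot H^{-1}$, the kernels of $A(0)$ and of its transpose are $V\cZ_{p}$ and $\cZ_{p}$.
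\end{proof}

Let $\cW$ be the class of functions $\mathsf A(\tau)=\mathsf A_{\infty}+\int e^{-\ii\tau\sigma}\mathsf K(\sigma)\dd\sigma$, with values in a Banach space, normed by $\|\mathsf A_{\infty}\|+\|\mathsf K\|_{L^{1}}$. The multiplier $\mathsf A(D_{s})=\mathsf A_{\infty}+\mathsf K*$ acts on bounded functions of $s$. We recall the local form of Wiener's lemma \cite{BP}.

\begin{lemma}\label{le:wiener}
Let $\mathsf A\in\cW$ take values in the bounded operators of a Banach space. Let $\chi$ be a smooth scalar function such that $\mathsf A(\tau)$ is invertible on $\operatorname{supp}\chi$. Assume that $\chi$ has compact support, or that $1-\chi$ has compact support and $\mathsf A_{\infty}=1$. Then $\chi\mathsf A^{-1}\in\cW$, and it is a locally Lipschitz function of $\mathsf A$.
\end{lemma}
\begin{proof}
Let $\chi_{1}\in C_{c}^{\infty}$ equal $1$ near $0$. As $r\to0$, the functions
\begin{equation*}
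\chi_{1}\Big(\frac{\tau-\tau_{0}}{r}\Big)(\mathsf A(\tau)-\mathsf A(\tau_{0}))\quad\text{and}\quad(1-\chi_{1}(r\tau))(\mathsf A(\tau)-\mathsf A_{\infty})
\end{equation*}
tend to $0$ in $\cW$, by continuity of translations in $L^{1}$. So, near each point of $\operatorname{supp}\chi$, and near infinity in the second case, $\mathsf A$ agrees with a small perturbation in $\cW$ of an invertible constant. The same holds for all nearby $\mathsf A$. We conclude by Neumann series and a finite partition of unity.
\end{proof}

A \emph{linear wave} at $p\in\cP$ is a triple $(\psi,g,b)$ of functions of $s\in\R$ such that
\begin{equation}\label{linwave}
b=\sF_{\ell}\psi+\sG_{\ell}g,\qquad g=Vb,
\end{equation}
and such that the norm
\begin{equation*}
\sup_{s}\Big(\|\psi(s)\|_{\cV}+\|g(s)\|_{H^{10}_{17/6}}+\|\jp y^{4/3}b(s)\|_{L^{\infty}}\Big)
\end{equation*}
is finite. A family of linear waves indexed by $p$ is \emph{regular} if this norm is locally bounded and $p\mapsto(\psi,g)\in L^{\infty}(\cV\times L^{2}_{19/10})$ is locally $\frac45$-H\"older. By \eqref{holder}, $p\mapsto b$ is then locally $\frac45$-H\"older in $L^{\infty}L^{2}_{-19/10}$ and $\frac13$-H\"older in $L^{\infty}L^{2}_{-3/2}$. Products are estimated by
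\begin{equation}\label{product}
\|Pbb'\|_{Y}\lesssim\|\jp yb\|_{L^{\infty}}\|b'\|_{L^{2}_{-3/2}}.
\end{equation}
For $\varphi\in\cV$ and $\tau\ne0$, set
\begin{equation*}
e_{\varphi}(\tau)=\hat\varphi(\tau)+\hat\sG(\tau)A(\tau)^{-1}V\hat\varphi(\tau),\quad\text{so that}\quad Ve_{\varphi}=A^{-1}V\hat\varphi.
\end{equation*}

\begin{lemma}\label{le:linwave}
Let $\varphi\in\cV$. Let $c\in L^{\infty}(\R)$ have its spectrum in a fixed compact subset of $\R\setminus\{0\}$. Then $\psi=c\varphi$, $b=e_{\varphi}(D_{s})c$, $g=Vb$ is a regular family of linear waves, with constants $O(\|c\|_{L^{\infty}})$.
\end{lemma}
\begin{proof}
The relations \eqref{linwave} hold by construction. The H\"older continuity follows from \eqref{holder} and Lemmas~\ref{le:A} and \ref{le:wiener}, applied on $L^{2}_{19/10}$. In particular $g\in L^{\infty}L^{2}_{7/6}$, so that $b\in L^{\infty}H^{1}_{-7/6}$. Since $b$ has bounded spectrum, the same holds for all $\partial_{s}^{i}b$. We have
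\begin{equation*}
\Delta_{\ell}b=\partial_{s}^{2}b-2\ell\cdot\nabla\partial_{s}b-Vb.
\end{equation*}
By induction, local elliptic estimates give $b\in L^{\infty}H^{10}_{-7/6}$. Hence $g\in L^{\infty}H^{10}_{17/6}$. Lemma~\ref{le:curve}, applied to the line $x=\ell t$, gives $|b|\lesssim\jp y^{-4/3}$.
\end{proof}

\subsection{Control of the kernel}
We first balance a constant field of sign $-\varsigma$ by the pressure of finitely many waves.

\begin{lemma}\label{le:balance}
Let $p_{0}\in\cP$. There is a finite set of indices $\alpha$ with the following property. For all sufficiently large $\tau_{\alpha}$, there exist $\varphi_{\alpha}\in\cV$, a neighborhood of $p_{0}$, and positive $\frac45$-H\"older functions $m_{\alpha}(p)$ on it such that, with $e_{\alpha}=e_{\varphi_{\alpha}}(\tau_{\alpha})$,
\begin{enumerate}
\item the linear forms $\phi\mapsto\int P|e_{\alpha}|^{2}\phi$ span the dual of $\cZ_{p}$;
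\item the function $6\sum_{\alpha}m_{\alpha}^{2}P|e_{\alpha}|^{2}-\varsigma V$ is orthogonal to $\cZ_{p}$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Step 1.} High frequency limit at $p=p_{0}$. For $\varphi=\cR(\zeta\otimes f)$, we compute
\begin{equation*}
\hat\varphi(\tau)(y)=\int_{\Sp}\hat\zeta\Big(\frac{\tau}{1-\omega\cdot\ell}\Big)\exp\Big(-\frac{\ii\tau\,\omega\cdot y}{1-\omega\cdot\ell}\Big)\frac{f(\omega)}{1-\omega\cdot\ell}\dd\omega.
\end{equation*}
The map $\omega\mapsto\omega/(1-\omega\cdot\ell)$ is a diffeomorphism onto the ellipsoid $\mathcal E=\{|\xi|=1+\ell\cdot\xi\}$. Let $y_{0}\in\R^{4}$ and $\omega_{0}\in\Sp$. Let $f_{0}\ne0$ be smooth on $\mathcal E$, and supported in a small cap around the point with outer normal $\omega_{0}$. For each $\tau>0$ we can choose $f$ so that
\begin{equation*}
\hat\varphi(\tau)(y)=\tau^{3/2}\int_{\mathcal E}e^{-\ii\tau\xi\cdot(y-y_{0})}f_{0}(\xi)\dd S(\xi).
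\end{equation*}
By stationary phase, $|\hat\varphi(\tau)|\lesssim|y-y_{0}|^{-3/2}$ uniformly in $\tau$. Moreover $|\hat\varphi(\tau)(y_{0}+r\omega)|^{2}\to\varpi(\omega)r^{-3}$ as $\tau\to\infty$, where $\varpi\ge0$ is continuous, even, not identically zero, and supported near $\pm\omega_{0}$. By the Riemann-Lebesgue lemma, $\hat\sG(\tau)\to0$ in the operator norm from $L^{2}_{3/2}$ to $L^{2}_{-3/2}$. Hence $e_{\varphi}(\tau)-\hat\varphi(\tau)\to0$ in $L^{2}_{-3/2}$. By dominated convergence, for $\phi\in\cZ_{p_{0}}$,
\begin{equation}\label{limitform}
\int P|e_{\varphi}(\tau)|^{2}\phi\longrightarrow\frac12\int_{\Sp}\varpi(\omega)\int_{\R}(P\phi)(y_{0}+r\omega)\dd r\dd\omega.
\end{equation}

\textbf{Step 2.} Convexity. Let $\phi\in\cZ_{p_{0}}\setminus\{0\}$. Either $-\varsigma\int V\phi<0$ or, by Lemma~\ref{le:line}, one of the limiting forms in \eqref{limitform} is negative at $\phi$. By compactness of the unit sphere of $\cZ_{p_{0}}$, finitely many limiting forms suffice; we index them by $\alpha$. For large $\tau_{\alpha}$, it remains true that at each $\phi\ne0$ one of the forms defined by $-\varsigma V$ and by the $P|e_{\alpha}|^{2}$ is negative. So the convex cone which they generate is the whole dual space.

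In particular this cone contains the opposite of their sum. This gives a linear relation in which all the coefficients are positive, which is (ii) at $p_{0}$. By (ii), the form $V$ is in the span of the others, which gives (i) at $p_{0}$. In the basis $(\phi_{k})$, all these forms are $\frac45$-H\"older in $p$. Hence (i) persists near $p_{0}$, and we can solve (ii) for the $m_{\alpha}^{2}$ near $p_{0}$.
\end{proof}

The next proposition contains all that we need about a single traveling wave.

\begin{proposition}[Frozen control problem]\label{pr:frozen}
There exist real-valued families indexed by $p\in\cP$ as follows.
\begin{enumerate}
\item A regular family of linear waves $(\psi^{0},g^{0},b^{0})$, and $h^{0}\in L^{\infty}Y$, such that
\begin{equation}\label{h0}
h^{0}=V(\sG_{\ell}h^{0}-\varsigma)+3P(b^{0})^{2}.
\end{equation}
\item A regular family of linear waves $(\psi^{1},g^{1},b^{1})$, and $h^{1}\in L^{\infty}Y$, depending linearly on a real $k\in L^{\infty}Y$, such that
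\begin{equation}\label{h1}
h^{1}=V\sG_{\ell}h^{1}+6Pb^{0}b^{1}+k-\mathsf R_{p}k,\qquad\|\mathsf R_{p}k\|_{L^{\infty}Y}\le\tfrac1{20}\|k\|_{L^{\infty}Y}.
\end{equation}
\end{enumerate}
The maps $p\mapsto h^{0},h^{1}\in L^{\infty}Y$ are locally $\frac13$-H\"older. All the local bounds are uniform for $\|k\|_{L^{\infty}Y}\le1$.
\end{proposition}
\begin{proof}
Proof of (i). Apply Lemma~\ref{le:balance} at every $p_{0}$, with frequencies $\tau_{\alpha}\ge1$ which are all distinct, also for different $p_{0}$. For instance, let their fractional part depend injectively on $p_{0}$. Take a locally finite smooth partition of unity of the form $\sum_{\iota}\chi_{\iota}^{2}=1$, subordinate to the resulting neighborhoods, and multiply the $m_{\alpha}$ of each neighborhood by $\chi_{\iota}$. We obtain $\varphi_{\alpha}$, distinct $\tau_{\alpha}$, and a locally finite family of functions $m_{\alpha}$ on $\cP$. Property (ii) of Lemma~\ref{le:balance} holds on $\cP$, and (i) holds with the indices such that $m_{\alpha}(p)\ne0$.

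By Lemma~\ref{le:linwave},
\begin{equation*}
b^{0}=\sum_{\alpha}m_{\alpha}\big(e^{\ii\tau_{\alpha}s}e_{\alpha}+e^{-\ii\tau_{\alpha}s}\bar e_{\alpha}\big)
\end{equation*}
defines a regular family. We have $3P(b^{0})^{2}-\varsigma V=\sum_{\tau}e^{\ii\tau s}f_{\tau}$, a finite sum. By \eqref{product}, the $f_{\tau}\in Y$ are locally $\frac13$-H\"older in $p$. Moreover $f_{0}=6\sum m_{\alpha}^{2}P|e_{\alpha}|^{2}-\varsigma V$ is orthogonal to $\cZ_{p}$.

Let $\mathsf Jh=\sum_{k}(\int h\phi_{k})V\phi_{k}$. The matrix $(\int V\phi_{k}\phi_{k'})$ is positive definite. Pairing with the $\phi_{k}$ and using Lemma~\ref{le:A}, we see that $A(0)+\mathsf J$ is invertible on $Y$, and that $\mathsf J(A(0)+\mathsf J)^{-1}f_{0}=0$. So \eqref{h0} holds with
\begin{equation*}
h^{0}=(A(0)+\mathsf J)^{-1}f_{0}+\sum_{\tau\ne0}e^{\ii\tau s}A(\tau)^{-1}f_{\tau}.
\end{equation*}

Proof of (ii). The equations are linear in the unknowns and have real coefficients, so we may use complex functions and take real parts at the end. We first solve \eqref{h1} exactly at a fixed $p=p_{0}$. Let $\alpha$ run over the indices with $m_{\alpha}(p_{0})\ne0$. Let $r>0$ be smaller than half of each $\tau_{\alpha}$ and of each $|\tau_{\alpha}-\tau_{\alpha'}|$, $\alpha\ne\alpha'$. For $|\tau|\le r$, $h\in Y$ and complex numbers $c=(c_{\alpha})$, set
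\begin{equation*}
\mathsf M(\tau)(h,c)=A(\tau)h-6\sum_{\alpha}m_{\alpha}P\bar e_{\alpha}\,e_{\varphi_{\alpha}}(\tau_{\alpha}+\tau)\,c_{\alpha}.
\end{equation*}
By \eqref{product} and Lemma~\ref{le:wiener}, $\mathsf M$ is the restriction of an element of $\cW$. By Lemmas~\ref{le:A} and \ref{le:balance} (i), $\mathsf M(0)$ maps onto $Y$. Let $\mathsf N$ be a bounded right inverse. Let $\chi_{0}$ equal $1$ near $0$, with support in $(-r,r)$ so small that $\mathsf M(\tau)\mathsf N$ is invertible there. Define
\begin{equation*}
(h',c)=\big(\chi_{0}\,\mathsf N(\mathsf M\mathsf N)^{-1}\big)(D_{s})k,\qquad b^{1}=\sum_{\alpha}e_{\varphi_{\alpha}}(D_{s})\big(e^{\ii\tau_{\alpha}s}c_{\alpha}\big),
\end{equation*}
with $\psi^{1},g^{1}$ given by Lemma~\ref{le:linwave}. The function
\begin{equation*}
f=k+6Pb^{0}b^{1}-A(D_{s})h'\in L^{\infty}Y
\end{equation*}
is the sum of $(1-\chi_{0})(D_{s})k$ and of terms whose spectra lie within $r$ of some $\tau_{\alpha}+\tau_{\alpha'}$, or of some $\tau_{\alpha}-\tau_{\alpha'}$ with $\alpha\ne\alpha'$. So its spectrum avoids a fixed neighborhood of $0$. Lemma~\ref{le:wiener} allows us to set $h^{1}=h'+A(D_{s})^{-1}f$, and \eqref{h1} holds at $p_{0}$ with $\mathsf R_{p_{0}}=0$.

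For $p$ near $p_{0}$, keep the same $c$ and $h^{1}$, and let $(\psi^{1},g^{1},b^{1})$ be the linear wave at $p$ given by Lemma~\ref{le:linwave}. By \eqref{holder} and \eqref{product}, $\mathsf R_{p}$ is continuous in operator norm, so \eqref{h1} holds near $p_{0}$. These local solutions can be glued by a smooth partition of unity on $\cP$, because \eqref{h1} is preserved by convex combinations.
\end{proof}

In this construction, $h^{1}-k$, $\mathsf R_{p}k$ and all the other functions are continuous in $(p,s)$. We can therefore substitute a function of $s$ for $p$.

\section{Dynamics close to a sum of $N$ solitons}\label{S3}
\subsection{Choice of the parameters}
We fix the data of Theorem~\ref{main}. Let $I=(0,\infty)$ if $\nu<1$, and $I=(-\infty,0)$ if $\nu>1$. Choose
\begin{equation*}
0.64\le\theta\le0.65\quad\text{such that}\quad d=-\nu-2\theta(1-\nu)\notin\mathbb Z,
\end{equation*}
and let $\kappa=\nu+\theta(1-\nu)$. For $t\in I$, set
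\begin{equation*}
\lambda=|t|^{\nu},\qquad s=\frac{|t|^{1-\nu}}{|1-\nu|},\qquad\rho=|t|^{\kappa-\nu}.
\end{equation*}
Then $\mathrm{d}s=\mathrm{d}t/\lambda$, $s\to\infty$ as $t\uparrow T_{+}$, and
\begin{equation*}
|t|\approx\lambda s,\qquad\rho\approx s^{\theta},\qquad|t|^{d}=\lambda^{-1}\rho^{-2}\approx s^{1-2\theta}|t|^{-1}.
\end{equation*}
This treats the global case and the blow-up case together. We use $t$ and $s$ interchangeably, and $s$ is always large. The values at $s'$ are denoted by $t',\lambda',\rho'$, and those at $s=2^{j}$ by $t_{j},\lambda_{j},\rho_{j}$. The interval $2^{j}\le s<2^{j+1}$ is the $j$-th \emph{block}.

Let $q_{n}$ and $\varsigma_{n}$ be the charge and the sign attached to $Q_{n}$ in \S\ref{SS:trans}.

\begin{lemma}\label{le:config}
There exist $\mu_{n}>0$, points $y_{n}$ such that the pairs $(\ell_{n},y_{n})$ are distinct, and real numbers $c_{n}$ depending only on $\ell_{n}$, such that for all $n$,
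\begin{equation}\label{sign}
\varsigma_{n}\bigg(c_{n}+\sum_{n'\ne n,\ \ell_{n'}=\ell_{n}}\frac{\mu_{n'}q_{n'}}{|\sL_{\ell_{n}}(y_{n}-y_{n'})|^{2}}\bigg)<0.
\end{equation}
If the speeds are distinct, one can take $\mu_{n}=1$ and $y_{n}=0$.
\end{lemma}
\begin{proof}
Consider the group of indices with a given speed $\ell$. If it has one element, or if all its charges vanish, take $c_{n}=-\varsigma_{n}$, $\mu_{n}=1$ and any distinct $y_{n}$. Otherwise pick $n_{0}$ with $q=q_{n_{0}}\ne0$, and set $y_{n_{0}}=0$, $\mu_{n_{0}}=\mu$, $c_{n}=-\mu q/2$. For the other indices, take $\mu_{n}=1$ and distinct points $y_{n}$, with $|\sL_{\ell}y_{n}|=2$ if $\varsigma_{n}=\varsigma_{n_{0}}$ and $|\sL_{\ell}y_{n}|=1$ if not. In these three cases, the bracket in \eqref{sign} is respectively $-\mu q/2$, $-\mu q/4$ and $\mu q/2$, up to $O(1)$. It suffices to take $\mu$ large.
\end{proof}

From now on we replace $Q_{n}$ by $\mu_{n}^{-1}Q_{n}(\cdot/\mu_{n})$, whose charge is $\mu_{n}q_{n}$. Thus we may assume that $\mu_{n}=1$. We set $x_{n}(t)=\ell_{n}t+\lambda\rho\,y_{n}$.

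Apply Proposition~\ref{pr:frozen} to each $Q_{n}$. Let $C(a_{*})$ bound all the resulting norms and H\"older constants on the compact set $\{a\ge a_{*}\}\subset\cP$. We choose a smooth function $a(s)\in(0,1]$, decreasing to $0$, such that
\begin{equation*}
|\partial_{s}^{i}a|\lesssim s^{-i}\quad\text{and}\quad C(a(s))\le\log s\quad\text{for $s$ large}.
\end{equation*}
For instance, let $a$ pass from $2^{1-i}$ to $2^{-i}$ by a fixed smooth profile while $\log s\in[r_{i},r_{i}+1]$, where $r_{i}\ge C(2^{-i})$ and $r_{i+1}\ge r_{i}+1$. The parameters of the $n$-th soliton are
\begin{equation*}
p_{n}(s)=\big(a(s),x_{n}'(t)\big)\in\cP.
\end{equation*}
We have $x_{n}'\to\ell_{n}$ and $|\partial_{s}^{i}x_{n}'|\lesssim\rho s^{-1-i}$ for $i\ge1$. In particular $|\partial_{s}p_{n}|\lesssim s^{-1}$.

\emph{Convention.} In the rest of the article, upper bounds written with $\lesssim$ or $O$ may contain a fixed power of $\log s$ (of $j$, in the $j$-th block). Every estimate which we use has a power of $s$ to spare.

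For $T\in I$ close to $T_{+}$, define the truncated cone
\begin{equation*}
\Omega_{T}=\{(t,x):T\le t<T_{+},\ |x|\le t-T+\bar\ell|T|\}.
\end{equation*}
These sets decrease as $T$ increases. The set $\Omega_{T}$ contains $\{t\ge T,\ |x|\le\bar\ell|t|\}$, and it contains the future light cone, up to time $T_{+}$, of each of its points. We fix a large constant $C_{0}$ and set
\begin{equation*}
M_{j}(t,x)=\frac{2^{(1-2\theta)j}}{|t_{j}|}\Big\langle\frac{(t,x)}{|t_{j}|}\Big\rangle^{-4/3},\qquad M^{T}=\sum_{2^{j+1}\ge s(T)/C_{0}}M_{j}.
\end{equation*}
Since $M_{j}\le2^{(1-2\theta)j}|t|^{-1}$, we have
\begin{equation}\label{Mlocal}
\lambda M^{T}\lesssim\rho^{-2}\quad\text{at time }t=T.
\end{equation}

\begin{lemma}[Background field]\label{le:back}
There is a free wave $v_{0}$ such that $|v_{0}|\lesssim M^{T}$ on $\Omega_{T}$, and
\begin{equation*}
v_{0}(t,x)=|t|^{d}H_{0}(x/t)\quad\text{for $|x|\le\bar\ell|t|$ and $t$ close to $T_{+}$},
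\end{equation*}
where $H_{0}$ is smooth and $H_{0}(\ell_{n})=c_{n}$ for all $n$.
\end{lemma}
\begin{proof}
For distinct $\ell$ in the unit ball, the functions $(1-\omega\cdot\ell)^{d}$ are linearly independent on $\Sp$. Indeed, restrict them to the unit circle of a plane, identified with $\mathbb C$, on which the $\ell$ have distinct projections $l$. They become $(1-(\bar lz+lz^{-1})/2)^{d}$. Since $d\notin\mathbb Z$, each nonconstant one has its own branch point $(1+\sqrt{1-|l|^{2}})/\bar l$. Hence there is $f\in C^{\infty}(\Sp)$ such that
\begin{equation*}
H_{0}(\ell)=\int_{\Sp}(1-\omega\cdot\ell)^{d}f(\omega)\dd\omega\quad\text{satisfies}\quad H_{0}(\ell_{n})=c_{n}.
\end{equation*}
The sequence $|t_{j}|$ is geometric. So there is an odd $c\in C_{c}^{\infty}(\R\setminus\{0\})$ with $\sum_{j\in\mathbb Z}|t_{j}|^{d}c(\sigma/|t_{j}|)=|\sigma|^{d}$ on $I$. Set
\begin{equation*}
w_{0}=\cR(c\otimes f),\qquad v_{0}(t,x)=\sum_{j\ge0}|t_{j}|^{d}\,w_{0}\big((t,x)/|t_{j}|\big).
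\end{equation*}
Since $c$ has mean zero, $w_{0}$ has finite energy. The $j$-th term has norm $\approx|t_{j}|^{d+1}\approx2^{(1-2\theta)j}$ in $\cH$, so the series converges. The formula for $v_{0}$ in $\{|x|\le\bar\ell|t|\}$ is immediate.

The image of $f\dd\omega$ under $\omega\mapsto\omega\cdot x/|x|$ has a density $\varpi_{x}$, which is uniformly $\frac12$-H\"older on $\R$ and supported in $[-1,1]$. We have $w_{0}=\int c(t-|x|r)\varpi_{x}(r)\dd r$, and $c$ has mean zero. Therefore $|w_{0}|\lesssim\jp{(t,x)}^{-3/2}$, and the $j$-th term is $O(M_{j})$. Finally, on $\Omega_{T}$ we have $t-\omega\cdot x\ge T-\bar\ell|T|$, and also $|t-\omega\cdot x|\le2|T|$ if $T_{+}=0$. So the terms with $2^{j+1}<s(T)/C_{0}$ vanish there.
\end{proof}

\subsection{Approximate solution and interactions}
For a given $n$, we use the variable $y=(x-x_{n}(t))/\lambda$. For a source $g(s,y)$ and a field $w(t,x)$, we set
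\begin{equation*}
g^{\sharp}(t,x)=\lambda^{-3}g(s,y),\qquad w^{\flat}(s,y)=\lambda w(t,x).
\end{equation*}
A source $g_{n}$ is always taken in the variables of the $n$-th soliton. We write $P,V,\ell$ for the objects attached to $Q_{n}$ and $p_{n}(s)$; in particular $\ell=x_{n}'(t)$. The advanced solution of $\Box w=F$ is
\begin{equation*}
\cG F(t)=\int_{t}^{T_{+}}\sS(t'-t)F(t')\dd t'.
\end{equation*}
On $\Omega_{T}$, it depends only on the restriction of $F$ to $\Omega_{T}$.

Let $\epsilon=\mathrm{d}\lambda/\mathrm{d}t=O(s^{-1})$. Let $\chi$ be a smooth radial cutoff, equal to $1$ on $\{|y|\le1\}$ and to $0$ on $\{|y|\ge2\}$. With a small $c_{0}>0$, define $U_{n}$ by
\begin{equation*}
U_{n}^{\flat}=\chi\Big(\frac{y}{c_{0}s}\Big)\big(P-\gamma^{2}(\ell\cdot y)Z\big),\qquad Z=(\partial_{s}a)\,\partial_{a}P-\epsilon(1+y\cdot\nabla)P\in\cZ_{p_{n}(s)}.
\end{equation*}
Let $B=\{|y|\le c_{0}\rho\}$, and let $\cB_{n}$ be the corresponding tube $\{|x-x_{n}(t)|\le c_{0}\lambda\rho\}$. We take $c_{0}$ so small that, for $s$ large:
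\begin{itemize}
\item the $U_{n}$ are supported in $\{|x|\le\bar\ell|t|\}$;
\item $U_{n}$ and $U_{n'}$ have disjoint supports if $\ell_{n}\ne\ell_{n'}$;
\item $|x_{n}-x_{n'}|\ge4c_{0}\lambda\rho$ if $n\ne n'$.
\end{itemize}

\begin{lemma}\label{le:error}
We have $U_{n}^{3}-\Box U_{n}=E_{n}^{\sharp}$, where $E_{n}$ is supported in $\{|y|\le2c_{0}s\}$ and $|\nabla^{i}E_{n}|\lesssim\rho s^{-2}\jp y^{-2-i}$ for all $i$. Moreover,
\begin{equation}\label{Ulimit}
\big\|\vec U_{n}(t)-\vec Q_{n}[\ell_{n},\lambda,x_{n}(t)]\big\|_{\cH}\to0\quad\text{as }t\uparrow T_{+}.
\end{equation}
\end{lemma}
\begin{proof}
Let $D_{i}=\partial_{s}-\ell\cdot\nabla-\epsilon(i+y\cdot\nabla)$. Then $\lambda^{2}\partial_{t}w=D_{1}w^{\flat}$, $\lambda^{3}\Box w=(D_{2}D_{1}-\Delta)w^{\flat}$, and $D_{2}\nabla=\nabla D_{1}$. We work in $\{|y|\le2c_{0}s\}$. We write $O_{*}(f)$ for a function bounded by $f$, the bound being multiplied by $s^{-1}$ for each $\partial_{s}$ and by $\jp y^{-1}$ for each $\nabla$. Let $\mathcal O$ denote any term $O_{*}(\rho s^{-2}\jp y^{-2})$.

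By \eqref{symbol}, $Z=O_{*}(s^{-1}\jp y^{-2})$ and $P_{1}=-\gamma^{2}(\ell\cdot y)Z=O_{*}(s^{-1}\jp y^{-1})$. Since $\partial_{s}\ell=O_{*}(\rho s^{-2})$, we find
\begin{gather*}
D_{1}P=-\ell\cdot\nabla P+Z+\mathcal O,\qquad D_{2}D_{1}P=(\ell\cdot\nabla)^{2}P-2\ell\cdot\nabla Z+\mathcal O,\\
D_{2}D_{1}P_{1}=(\ell\cdot\nabla)^{2}P_{1}+\mathcal O,\qquad(P+P_{1})^{3}=P^{3}+VP_{1}+\mathcal O.
\end{gather*}
Since $(\Delta_{\ell}+V)Z=0$, we have $-(\Delta_{\ell}+V)P_{1}=2\ell\cdot\nabla Z$. The terms in $Z$ cancel, and the error of $P+P_{1}$ is $\mathcal O$. The cutoff produces terms $O_{*}(s^{-4})$ supported where $|y|\approx s$, which are also $\mathcal O$. Finally, \eqref{Ulimit} follows from \eqref{symbol}, the formula for $D_{1}P$, and $p_{n}(s)\to(0,\ell_{n})$.
\end{proof}

The external field felt by the $n$-th soliton is $\Xi_{n}=(v_{0}+\sum_{n'\ne n}U_{n'})^{\flat}$. On $B$ we have $v_{0}^{\flat}=\rho^{-2}H_{0}(x/t)$. Only the $U_{n'}$ with $\ell_{n'}=\ell_{n}$ contribute, and they are evaluated at $y+\rho(y_{n}-y_{n'})$ in their own variables. Hence $\rho^{2}\Xi_{n}(s,0)$ converges to the bracket in \eqref{sign}. We can therefore define $\beta_{n}(s)>0$ by $\Xi_{n}(s,0)=-\varsigma_{n}\beta_{n}^{2}$. By \eqref{symbol},
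\begin{equation}\label{bias}
\beta_{n}\approx\rho^{-1},\qquad|\partial_{s}\beta_{n}|\lesssim\rho^{-1}s^{-1},\qquad|\Xi_{n}+\varsigma_{n}\beta_{n}^{2}|\lesssim\rho^{-3}|y|\ \text{ on }B.
\end{equation}

\subsection{Decomposition of the solution}
Let $s_{*}$ be large, and let $T_{*}$ be the corresponding time. For $n=1,\dots,N$, let $k_{n}$ be in the unit ball of $L^{\infty}([s_{*},\infty);Y)$, extended by zero. The estimates below are uniform in $s_{*}$ and $(k_{n})$. Set $\eta(s)=s^{-1/100}$.

For each $\bar s\ge s_{*}/2$, take the objects of Proposition~\ref{pr:frozen} for $Q=Q_{n}$, $p=p_{n}(\bar s)$ and $k=k_{n}$. Define the following functions of $s\in\R$, with parameters frozen at $\bar s$:
\begin{equation}\label{frozen}
\begin{aligned}
(\psi_{n}^{\bar s},g_{n}^{\bar s},b_{n}^{\bar s})&=\beta_{n}(\bar s)\big[(\psi^{0},g^{0},b^{0})+\eta(\bar s)(\psi^{1},g^{1},b^{1})\big],\\
h_{n}^{\bar s}&=\beta_{n}^{2}(\bar s)\big[h^{0}+\eta(\bar s)h^{1}\big].
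\end{aligned}
\end{equation}
The linear wave frozen at $s$ has norm $O(\rho^{-1})$, and $\|h_{n}^{s}\|_{L^{\infty}Y}\lesssim\rho^{-2}$. For $|s'-s|\le s/2$,
\begin{equation}\label{slow}
\begin{aligned}
\|(\psi_{n}^{s'},g_{n}^{s'})-(\psi_{n}^{s},g_{n}^{s})\|_{L^{\infty}(\cV\times L^{2}_{19/10})}&\lesssim\rho^{-1}(|s'-s|/s)^{4/5},\\
\|h_{n}^{s'}-h_{n}^{s}\|_{L^{\infty}Y}&\lesssim\rho^{-2}(|s'-s|/s)^{1/3}.
\end{aligned}
\end{equation}
The actual controls and sources are
\begin{equation*}
\psi_{n}(s)=\psi_{n}^{s}(s),\qquad g_{n}(s)=g_{n}^{s}(s),\qquad h_{n}(s)=h_{n}^{s}(s).
\end{equation*}
They generate the fields
\begin{equation*}
v_{n}(t,x)=\int_{s_{*}/2}^{\infty}\frac1{\lambda'}\big[\psi_{n}(s')\big]\Big(\frac{t-t'}{\lambda'},\frac{x-x_{n}(t')}{\lambda'}\Big)\dd s',\qquad b_{n}=v_{n}+\cG g_{n}^{\sharp}.
\end{equation*}
With one more unknown function $z$, we look for a solution of the form
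\begin{equation}\label{ansatz}
u=u_{1}+u_{2},\qquad u_{1}=v_{0}+\sum_{n}\big(U_{n}+\cG E_{n}^{\sharp}+b_{n}\big),\qquad u_{2}=z+\sum_{n}\cG h_{n}^{\sharp}.
\end{equation}
The part $u_{1}$ will be estimated pointwise, and $u_{2}$ in Strichartz norms. We set $\|w\|_{S(\Omega)}=\|\one_{\Omega}w\|_{L^{3}L^{6}}+\|\one_{\Omega}w\|_{L^{\infty}L^{4}}$.

\begin{lemma}[Global bounds]\label{le:global}
Let $T\ge T_{*}$, and let $s,\rho$ be evaluated at $T$.
\begin{enumerate}
\item The function $v_{n}$ is a free wave, and $\|\vec v_{n}\|_{\cH}\to0$ as $s_{*}\to\infty$. On $[T,T_{+})\times\R^{4}$, the norms in $L^{3}L^{6}$ and in $L^{\infty}\cH$ are $O(\rho^{-1}s^{1/2})$ for $\cG g_{n}^{\sharp}$ and $\cG E_{n}^{\sharp}$, and $O(\rho^{-2}s^{1/2})$ for $\cG h_{n}^{\sharp}$.
\item We have $|\cG E_{n}^{\sharp}|\lesssim s^{-1/20}M^{T}$ on $\Omega_{T}$, and $|b_{n}|\lesssim s^{-1/20}M^{T}$ on $\Omega_{T}\setminus\cB_{n}$.
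\item At time $T$, we have $|b_{n}^{\flat}|\lesssim\rho^{-1}\jp y^{-1}$ on $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Proof of (i). Let $f(s')\in Y$ be supported in one block. By \eqref{ld1} with $m=3/2$, the free wave $\int\sS(t'-t)f^{\sharp}(t')\dd t'$ has squared energy norm
\begin{multline*}
\iint\big(\cos((t'-t'')\sqrt{-\Delta})f^{\sharp}(t'),f^{\sharp}(t'')\big)_{L^{2}}\dd t'\dd t''\\
\lesssim\iint\jp{s'-s''}^{-3/2}\|f(s')\|_{Y}\|f(s'')\|_{Y}\dd s'\dd s''\lesssim\|f\|^{2}_{L^{2}Y}.
\end{multline*}
This bounds $\cG f^{\sharp}$ in $L^{\infty}\cH$ by $\|f\|_{L^{2}Y}$. Since $2<3$, the Strichartz estimate and the Christ-Kiselev lemma \cite{CK} give the same bound in $L^{3}L^{6}$. We apply this to $g_{n}$ and $h_{n}$, and sum over the blocks, using $\theta>1/2$.

Similarly, take the energy scalar product of the waves emitted in $v_{n}$ at two times $s',s''$ of the $j$-th block. Evaluating it at $t'$ and using \eqref{ld4}, we find that it is $O(\rho_{j}^{-2}\jp{s'-s''}^{-3/2})$. So this block contributes $O(\rho_{j}^{-1}2^{j/2})$ to the norm of $v_{n}$. Finally, $\|E_{n}^{\sharp}\|_{L^{1}([T,T_{+});L^{2})}\lesssim\rho s^{-1}\le\rho^{-1}s^{1/2}$.

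Proof of (ii) and (iii). The wave emitted at $s'$ in $v_{n}$ is supported in $\{t-|x|\le t'+\bar\ell|t'|\}$. It vanishes on $\Omega_{T}$ if $s'\le s/C_{0}$. The advanced fields involve only $s'\ge s$. So only the blocks which appear in $M^{T}$ contribute.

Let $\delta_{j}$ be the distance from $(t,x)$ to the part of the curve $(t',x_{n}(t'))$ which lies in the $j$-th block. By Lemma~\ref{le:curve}, this block contributes to $b_{n}$ at most
\begin{equation*}
\lesssim\lambda_{j}^{-1}\rho_{j}^{-1}\jp{\delta_{j}/\lambda_{j}}^{-4/3}.
\end{equation*}
Suppose that $(t,x)\notin\cB_{n}$, or that $2^{j}$ is not comparable to $s(t)$. Then $\delta_{j}\gtrsim\lambda_{j}\rho_{j}$, and also $\delta_{j}\gtrsim|(t,x)|$ if $|(t,x)|\gg|t_{j}|$. So $\jp{\delta_{j}/\lambda_{j}}\gtrsim\rho_{j}\jp{(t,x)/|t_{j}|}$, and the contribution is
\begin{equation}\label{farblock}
\lesssim\rho_{j}^{-1/3}M_{j}.
\end{equation}
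This proves the bound on $b_{n}$ in (ii). Together with \eqref{Mlocal}, it also gives (iii), since $\delta_{j}\gtrsim\lambda|y|$ and $|y|\lesssim\rho$ on $B$.

In the $j$-th block, split $E_{n}$ into $O(j)$ smooth pieces, supported where $\jp y\approx r$, with $r\lesssim2^{j}$ dyadic. Each piece is $\rho_{j}2^{-2j}r^{-2}$ times a function of $y/r$ which is bounded in $C_{c}^{\infty}$. By Lemma~\ref{le:curve} with $\Lambda=r\lambda_{j}\lesssim|t_{j}|$, it contributes to $\cG E_{n}^{\sharp}$ at most
\begin{equation*}
\lesssim\lambda_{j}^{-1}\rho_{j}2^{-2j}\jp{\delta_{j}/(r\lambda_{j})}^{-4/3}\lesssim\rho_{j}^{3}2^{-2j}M_{j}.
\end{equation*}
Since $3\theta-2\le-1/20$, the proof is complete.
\end{proof}

We now compare the actual fields near a soliton with the frozen ones. The first estimate is the delicate one: $b_{n}$ has size $\rho^{-1}$, and must be known with an error smaller than $\rho^{-2}$.

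\begin{lemma}[Freezing the parameters]\label{le:freeze}
For $s\ge s_{*}$, in the variables of the $n$-th soliton,
\begin{equation*}
\big\|\one_{B}\big(b_{n}^{\flat}(s)-b_{n}^{s}(s)\big)\big\|_{X}+\Big\|\sum_{n'}(\cG h_{n'}^{\sharp})^{\flat}(s)-(\sG_{\ell}h_{n}^{s})(s)\Big\|_{X}\lesssim\rho^{-2}s^{-1/20}.
\end{equation*}
\end{lemma}
\begin{proof}
\textbf{Step 1.} Contribution of the $n$-th soliton for $s/C_{0}\le s'\le C_{0}s$. The fields $v_{n}^{\flat}$, $(\cG g_{n}^{\sharp})^{\flat}$ and $(\cG h_{n}^{\sharp})^{\flat}$ are of the form
\begin{equation*}
\int\vartheta\,\varphi_{s'}(\sigma,\xi+\vartheta y)\dd s',\qquad\vartheta=\frac{\lambda}{\lambda'},\quad\sigma=\frac{t-t'}{\lambda'},\quad\xi=\frac{x_{n}(t)-x_{n}(t')}{\lambda'}.
\end{equation*}
Here $\varphi_{s'}=\psi_{n}(s')$ in the first case. In the other two, $\varphi_{s'}(\sigma)=\one_{\sigma<0}\sS(-\sigma)f(s')$ with $f=g_{n}$ or $h_{n}$. Let $\sigma_{0}=s-s'$. We have $\vartheta\approx1$, $\sigma/\sigma_{0}\approx1$, $|\xi|\le\bar\ell|\sigma|$, and
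\begin{equation*}
|\vartheta-1|\lesssim|\sigma_{0}|/s,\qquad|\sigma-\sigma_{0}|+|\xi-\ell\sigma_{0}|\lesssim\sigma_{0}^{2}/s.
\end{equation*}
Set $(\mathsf a,m)=(\rho^{-1},12/5)$ in the first two cases, and $(\mathsf a,m)=(\rho^{-2},3/2)$ in the third. By \eqref{ld1} and \eqref{ld4}, along the segment from $(\vartheta,\sigma,\xi)$ to $(1,\sigma_{0},\ell\sigma_{0})$, the integrand and its derivatives in $(\sigma,\xi)$ are $O(\mathsf a\jp{\sigma_{0}}^{-m})$ in $X$. Its derivative in $\vartheta$ costs one power of $y$, and is $O(\mathsf a\jp{\sigma_{0}}^{-7/5})$.

Discard the range $|\sigma_{0}|\ge s^{1/2}$. In the remaining range, replace the integrand by $\varphi_{s'}(\sigma_{0},y+\ell\sigma_{0})$. The error in $X$ is
\begin{equation*}
\lesssim\mathsf a\int_{\R}\min\big(1,\jp{\sigma_{0}}^{2}/s\big)\jp{\sigma_{0}}^{-m}\dd\sigma_{0}\lesssim\mathsf a\,s^{(1-m)/2},
\end{equation*}
that is, $\rho^{-1}s^{-7/10}$ or $\rho^{-2}s^{-1/4}$.

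Next, replace $\psi_{n}(s'),g_{n}(s'),h_{n}(s')$ by $\psi_{n}^{s}(s'),g_{n}^{s}(s'),h_{n}^{s}(s')$. By \eqref{slow}, and by \eqref{ld1}, \eqref{ld4} with the exponents $19/10$ and $3/2$, the error is $O(\rho^{-1}s^{-4/5})$ or $O(\rho^{-2}s^{-1/3})$. Restoring the range $|\sigma_{0}|\ge s^{1/2}$ costs $O(\mathsf a\,s^{(1-m)/2})$ again. It produces $\sF_{\ell}\psi_{n}^{s}+\sG_{\ell}g_{n}^{s}=b_{n}^{s}$ and $\sG_{\ell}h_{n}^{s}$. Since $\theta\le0.65$, all these errors are $O(\rho^{-2}s^{-1/20})$.

\textbf{Step 2.} Other contributions to $b_{n}$. The times $s'\le s/C_{0}$ do not contribute on $B$. By \eqref{farblock} and \eqref{Mlocal}, the times $s'\ge C_{0}s$ contribute $O(\rho^{-7/3})$ pointwise on $B$.

\textbf{Step 3.} Contribution of $h_{n'}$ for $n'\ne n$ and $s\le s'\le C_{0}s$. Let
\begin{equation*}
\sigma=\frac{t'-t}{\lambda},\qquad R=\sigma-\frac{|x_{n}(t)-x_{n'}(t')|}{\lambda}.
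\end{equation*}
The function $R$ of $s'$ is bi-Lipschitz, and $\sigma+|R|\gtrsim\rho$. By \eqref{ld1} and \eqref{ld3}, the contribution in $X$ is
\begin{equation*}
\lesssim\rho^{-2}\int_{\R}\min\big(\jp R^{-3/2},\rho^{-3/5}\big)\dd R\lesssim\rho^{-2-1/5}.
\end{equation*}

\textbf{Step 4.} Contribution of any $h_{n'}$ for $s'\ge C_{0}s$. Let $\Lambda=\max(\lambda,\lambda')$. Then
\begin{equation*}
t'-t-|x_{n}(t)-x_{n'}(t')|\gtrsim|t|+|t'|\gtrsim\Lambda s.
\end{equation*}
Let $w=\sS(t'-t)h_{n'}^{\sharp}(t')$. Apply \eqref{ld1} with $m=4/3$ at the scale $\Lambda$, and then the Sobolev inequality. Since $\Lambda\ge\lambda'$, we get
\begin{equation*}
\big\|\jp{(x-x_{n}(t))/\Lambda}^{-4/3}w\big\|_{L^{4}}\lesssim s^{-4/3}(\lambda')^{-1}\|h_{n'}(s')\|_{Y}.
\end{equation*}
The left-hand side controls $\|w^{\flat}\|_{X}$, because $\Lambda\ge\lambda$ and $\jp y^{4/3-12/5}\in L^{4}$. Integrating in $t'$, the contribution is $\lesssim s^{-4/3}\int_{s}^{\infty}(\rho')^{-2}\dd s'\lesssim\rho^{-2}s^{-1/3}$.
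\end{proof}

\section{Proof of Theorem~\ref{main}}\label{S4}
The main point is to solve the equation inside the cone $\Omega_{T_{*}}$.

\begin{proposition}\label{pr:main}
For $s_{*}$ large enough, there exist $k_{1},\dots,k_{N}$ in the unit ball and $F\in L^{1}([T_{*},T_{+});L^{2})$ such that the function $u$ given by \eqref{ansatz}, with $z=\cG F$, satisfies
\begin{equation*}
\Box u=\one_{\Omega_{T_{*}}}u^{3}\quad\text{on }[T_{*},T_{+})\times\R^{4}.
\end{equation*}
\end{proposition}

We prove it in \S\ref{SS:set}--\S\ref{SS:end}, and we deduce Theorem~\ref{main} in \S\ref{SS:thm}.

\subsection{Fixed point setting}\label{SS:set}
Let $\cB=\bigcup_{n}\cB_{n}$, a disjoint union. We split the nonlinear interactions into local sources $\mathcal N_{n}$ and a far source $F$:
\begin{align*}
\mathcal N_{n}^{\sharp}&=\one_{\cB_{n}}\Big(u^{3}-u_{2}^{3}-\sum_{n'}U_{n'}^{3}\Big),\\
F&=\one_{\cB}u_{2}^{3}+\one_{\Omega_{T_{*}}\setminus\cB}\Big(u^{3}-\sum_{n'}U_{n'}^{3}\Big).
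\end{align*}
By \eqref{ansatz} and Lemma~\ref{le:error}, $\Box u=\sum_{n}(U_{n}^{3}+g_{n}^{\sharp}+h_{n}^{\sharp})+\Box z$. For $t\ge T_{*}$, the $U_{n}$ are supported in $\Omega_{T_{*}}$. So it suffices to solve
\begin{equation}\label{system}
g_{n}+h_{n}=\mathcal N_{n}\ \text{ for }s\ge s_{*},\qquad z=\cG F\ \text{ on }\Omega_{T_{*}}.
\end{equation}
The unknowns are $k=(k_{n})$ and the function $z$ on $\Omega_{T_{*}}$. We use the complete norm
\begin{multline*}
\|(k,z)\|=\max_{n}\|k_{n}\|_{L^{\infty}Y}+\sup_{T\ge T_{*}}\rho^{2}s^{-1/2}\|z\|_{S(\Omega_{T})}\\
+\max_{n}\operatorname*{ess\,sup}_{s\ge s_{*}}\rho^{2}s^{1/50}\|\one_{B}z^{\flat}(s)\|_{X},
\end{multline*}
where $s,\rho$ are evaluated at $T$ in the second term. The solutions of \eqref{system} are the fixed points of
\begin{equation*}
\Phi(k,z)=\bigg(\Big(k_{n}-\frac{g_{n}+h_{n}-\mathcal N_{n}}{\beta_{n}^{2}\eta}\Big)_{n},\ \cG F\bigg).
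\end{equation*}
In the next two subsections we assume $\|(k,z)\|\le1$. By Lemma~\ref{le:global} (i),
\begin{equation}\label{u2}
\|u_{2}\|_{S(\Omega_{T})}\lesssim\rho^{-2}s^{1/2}.
\end{equation}

\subsection{Estimate of the local sources}
\begin{lemma}\label{le:near}
For almost all $s\ge s_{*}$,
\begin{equation*}
\big\|g_{n}+h_{n}-\mathcal N_{n}-\beta_{n}^{2}\eta\,(k_{n}-\mathsf R_{p_{n}(s)}k_{n})\big\|_{Y}\lesssim\rho^{-2}s^{-1/50},
\end{equation*}
where all the functions are evaluated at $s$.
\end{lemma}
\begin{proof}
We use the variables of the $n$-th soliton, and set
\begin{equation*}
\Theta=U_{n}^{\flat},\quad w=(u_{1}-U_{n})^{\flat},\quad r=u_{2}^{\flat},\quad \mathsf b=b_{n}^{s}(s),\quad \mathsf h=(\sG_{\ell}h_{n}^{s})(s).
\end{equation*}
By \eqref{Mlocal}, \eqref{bias}, \eqref{u2} and Lemma~\ref{le:global}, we have on $B$
\begin{equation}\label{sizes}
|w|+|\mathsf b|\lesssim\rho^{-1}\jp y^{-1}\lesssim\jp y^{-2},\qquad\|r\|_{L^{4}(B)}\lesssim\rho^{-2}s^{1/2}\le\rho^{-1}s^{-1/8}.
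\end{equation}
Moreover $|\Theta-P|\lesssim s^{-1}\jp y^{-1}$ on $B$, and $|U_{n'}^{\flat}|\lesssim\rho^{-2}$ on $B$ for $n'\ne n$.

\textbf{Step 1.} Expansion. On $B$, we have $\mathcal N_{n}=(\Theta+w+r)^{3}-\Theta^{3}-r^{3}+O(\rho^{-6})$. Therefore
\begin{multline*}
|\mathcal N_{n}-V(w+r)-3Pw^{2}|\\
\lesssim s^{-1}\jp y^{-3}(|w|+|r|)+\jp y^{-2}(|w||r|+r^{2})+\rho^{-3}\jp y^{-3}.
\end{multline*}
By \eqref{sizes} and the H\"older inequality, the norms in $Y$ of these three terms, restricted to $B$, are $O(s^{-1}\rho^{-1})$, $O(\rho^{-2}s^{-1/8})$ and $O(\rho^{-5/2})$. They are all $O(\rho^{-2}s^{-1/8})$.

\textbf{Step 2.} Replacement by the frozen fields. We have
\begin{equation*}
w=b_{n}^{\flat}+\Xi_{n}+\sum_{n'\ne n}b_{n'}^{\flat}+\sum_{n'}(\cG E_{n'}^{\sharp})^{\flat}.
\end{equation*}
The two sums are $O(\rho^{-2}s^{-1/20})$ on $B$, by Lemma~\ref{le:global} (ii) and \eqref{Mlocal}. By \eqref{bias}, $\|\one_{B}(\Xi_{n}+\varsigma_{n}\beta_{n}^{2})\|_{X}\lesssim\rho^{-2-2/5}$. Using Lemma~\ref{le:freeze} and the bound on $z$, we obtain
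\begin{equation*}
\|\one_{B}(w-\mathsf b+\varsigma_{n}\beta_{n}^{2})\|_{X}+\|\one_{B}(r-\mathsf h)\|_{X}\lesssim\rho^{-2}s^{-1/50}.
\end{equation*}
Multiplication by $V$ maps $X$ to $Y$, which handles the linear terms. For the quadratic term, we have $\|\one_{B}(w-\mathsf b)\|_{X}\lesssim\rho^{-2}$, and so, by \eqref{sizes},
\begin{equation*}
\|\one_{B}P(w^{2}-\mathsf b^{2})\|_{Y}\lesssim\rho^{-2}\sup_{B}\Big(\jp y^{\frac32-2+\frac{12}5}\rho^{-1}\jp y^{-1}\Big)\lesssim\rho^{-2-1/10}.
\end{equation*}

Outside $B$, we use $|\mathsf b|\lesssim\rho^{-1}\jp y^{-4/3}$ and $\|\mathsf h\|_{X}\lesssim\rho^{-2}$. They show that $V\mathsf b$, $P\mathsf b^{2}$ and $V(\mathsf h-\varsigma_{n}\beta_{n}^{2})$, restricted to the complement of $B$, are $O(\rho^{-2-1/10})$ in $Y$. We conclude that
\begin{equation}\label{Nfrozen}
\big\|\mathcal N_{n}-V(\mathsf b+\mathsf h-\varsigma_{n}\beta_{n}^{2})-3P\mathsf b^{2}\big\|_{Y}\lesssim\rho^{-2}s^{-1/50}.
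\end{equation}

\textbf{Step 3.} The frozen identities. By \eqref{linwave}, \eqref{h0}, \eqref{h1} and \eqref{frozen}, at time $s$,
\begin{equation*}
g_{n}+h_{n}=V(\mathsf b+\mathsf h-\varsigma_{n}\beta_{n}^{2})+3P\mathsf b^{2}+\beta_{n}^{2}\eta(k_{n}-\mathsf R_{p_{n}(s)}k_{n})-3\beta_{n}^{2}\eta^{2}P(b^{1})^{2}.
\end{equation*}
The last term is $O(\rho^{-2}s^{-1/50})$ in $Y$. Subtracting \eqref{Nfrozen} proves the lemma.
\end{proof}

\subsection{Estimate of the far source}
\begin{lemma}\label{le:far}
Let $T\ge T_{*}$, and let $s,\rho$ be evaluated at $T$. Then
\begin{equation*}
\|F\|_{L^{1}L^{2}(\Omega_{T})}\lesssim\rho^{-2}s^{1/2-1/20},\qquad\|\one_{B}(\cG F)^{\flat}(s)\|_{X}\lesssim\rho^{-2}s^{-1/20}.
\end{equation*}
\end{lemma}
\begin{proof}
Outside the tubes we have $|U_{n}|\lesssim\lambda^{-1}\rho^{-2}\one_{|x|\le|t|}$, with $\lambda,\rho$ evaluated at $t$. So $|U_{n}|\lesssim M^{T}$ on $\Omega_{T}\setminus\cB$. By Lemmas~\ref{le:back} and \ref{le:global}, $|u_{1}|\lesssim M^{T}$ there as well. Hence
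\begin{equation*}
|F|\lesssim(M^{T})^{3}+|u_{2}|^{3}\quad\text{on }\Omega_{T}.
\end{equation*}
By \eqref{u2}, $\|u_{2}^{3}\|_{L^{1}L^{2}(\Omega_{T})}\lesssim\rho^{-6}s^{3/2}\le\rho^{-2}s^{-1}$. This term satisfies both estimates, by the energy and Hardy inequalities.

Since $\jp{(t,x)}^{-4/3}\in L^{3}L^{6}$, we have $\|M^{T}\|_{L^{3}L^{6}}\lesssim s^{1-2\theta}$. Thus
\begin{equation*}
\|(M^{T})^{3}\|_{L^{1}L^{2}}\lesssim\rho^{-2}s^{1/2}\,s^{5/2-4\theta}.
\end{equation*}
As $\theta\ge0.64$, we have $5/2-4\theta<-1/20$, and the first estimate follows.

For the second estimate we must gain a factor $s^{-1/2}$. By \eqref{ld2} and scaling,
\begin{equation*}
\|\one_{B}(\cG F)^{\flat}(s)\|_{X}\lesssim\|\mathsf wF\|_{L^{1}L^{2}(\Omega_{T})},\qquad\mathsf w(t,x)=\Big\langle\frac{|t-T|-|x-x_{n}(T)|}{\lambda(T)}\Big\rangle^{-3/4}.
\end{equation*}
We claim that $\int_{|x|\le R}\mathsf w^{2}\dd x\lesssim R^{4}/s$ for all $R>0$ and $|t|\le R$. If $R\le c|T|$ with $c$ small, then $\mathsf w\lesssim s^{-3/4}$ on this set, because $|x_{n}(T)|\le\bar\ell|T|$. Otherwise the integral is $\lesssim\lambda(T)R^{3}\lesssim R^{4}/s$, because a sphere meets a ball of radius $R$ in a set of area $O(R^{3})$.

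It follows that $\|\mathsf w^{1/3}\|_{L^{3}L^{6}(|(t,x)|\le R)}\lesssim Rs^{-1/6}$. Summing over $R=2^{i}|t_{j}|$, $i\ge0$, we get $\|\mathsf w^{1/3}M_{j}\|_{L^{3}L^{6}}\lesssim2^{(1-2\theta)j}s^{-1/6}$. Summing over $j$,
\begin{equation*}
\|\mathsf w(M^{T})^{3}\|_{L^{1}L^{2}}\lesssim s^{3-6\theta-1/2}\lesssim\rho^{-2}s^{5/2-4\theta},
\end{equation*}
which completes the proof.
\end{proof}

\subsection{End of the proof of Proposition~\ref{pr:main}}\label{SS:end}
By Lemma~\ref{le:near} and \eqref{bias}, the $n$-th component of $\Phi(k,z)$ at time $s$ is $(\mathsf R_{p_{n}(s)}k_{n})(s)+O(s^{-1/100})$ in $Y$. By Lemma~\ref{le:far} and the Strichartz estimate, the norm of the last component tends to $0$ as $s_{*}\to\infty$. In view of \eqref{h1}, for $s_{*}$ large,
\begin{equation*}
\|\Phi(k,z)\|\le\tfrac1{10}\quad\text{whenever }\|(k,z)\|\le1.
\end{equation*}
The functions $g_{n}$, $h_{n}$, $u_{1}$ and $u_{2}$ are affine in $(k,z)$. So the restriction of $\Phi$ to any line is a polynomial of degree at most $3$. By Bernstein's inequality, such a polynomial, if bounded by $\frac1{10}$ on $[-\frac12,\frac12]$, has a derivative at $0$ of norm at most $\frac6{10}$. Hence $\Phi$ is a contraction of the closed ball of radius $\frac12$ into itself. Its fixed point solves \eqref{system}, and $F\in L^{1}L^{2}$ by Lemma~\ref{le:far}. We extend $z$ outside $\Omega_{T_{*}}$ by the formula $z=\cG F$. This does not change $\mathcal N_{n}$ or $F$, and Proposition~\ref{pr:main} is proved. \qed

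\subsection{Proof of Theorem~\ref{main} from Proposition~\ref{pr:main}}\label{SS:thm}
The free waves which vanish on some $\Omega_{T}$ are dense in the energy space. If $T_{+}=0$, take data at time $0$ which vanish near the origin. If $T_{+}=+\infty$, take the waves $\cR c$ with $c$ smooth, compactly supported and of mean zero.

Let $\tilde v$ be such a wave, at distance less than $\varepsilon/2$ from $v^{\star}-v_{0}$. Choose $s_{*}$ so large that Proposition~\ref{pr:main} applies, that $\tilde v=0$ on $\Omega=\Omega_{T_{*}}$, and that $\sum_{n}\|\vec v_{n}\|_{\cH}<\varepsilon/2$. Then the free wave
\begin{equation*}
v=\tilde v+v_{0}+\sum_{n=1}^{N}v_{n}
\end{equation*}
satisfies $\|\vec v(0)-\vec v^{\,\star}(0)\|_{\cH}<\varepsilon$.

Let $u$ be given by Proposition~\ref{pr:main}. By \eqref{ansatz}, Lemma~\ref{le:global} (i) and $F\in L^{1}L^{2}$, the function
\begin{equation*}
w=u+\tilde v-\sum_{n}U_{n}
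\end{equation*}
belongs to $L^{3}([T_{*},T_{+});L^{6})$. Moreover $\vec w$ is continuous in $\cH$, and $\|\vec w(t)-\vec v(t)\|_{\cH}\to0$ as $t\uparrow T_{+}$.

Take $T_{1}\ge T_{*}$ so close to $T_{+}$ that $w$ is small in $L^{3}([T_{1},T_{+});L^{6})$. By the Strichartz estimate and a contraction in this space, there is a solution $\tilde z$ of
\begin{equation*}
\tilde z=\cG\big(\one_{\Omega^{c}}(w+\tilde z)^{3}\big).
\end{equation*}
The pair $(\tilde z,\partial_{t}\tilde z)$ is continuous in $\cH$ and tends to $0$ as $t\uparrow T_{+}$. By finite speed of propagation, $\tilde z=0$ on $\Omega$.

Set $\tilde u=u+\tilde v+\tilde z$. On $\Omega$ we have $\tilde u=u$. Outside $\Omega$ the $U_{n}$ vanish, so $\tilde u=w+\tilde z$. Therefore
\begin{equation*}
\Box\tilde u=\one_{\Omega}u^{3}+\one_{\Omega^{c}}(w+\tilde z)^{3}=\tilde u^{3}\quad\text{on }[T_{1},T_{+})\times\R^{4}.
\end{equation*}
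Finally, $\tilde u-v-\sum_{n}U_{n}=(w-v)+\tilde z$ tends to $0$ in the energy norm. Together with \eqref{Ulimit}, and after undoing the normalization $\mu_{n}=1$, this gives \eqref{limit} for the solution $\tilde u$. Theorem~\ref{main} is proved. \qed

\end{document}
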